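\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Var}{Var}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathbb X}
\newcommand{\E}{\mathbb E}
\newcommand{\V}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\N}{\mathcal N}
\newcommand{\Nl}{\mathcal N_{\rm l}}
\newcommand{\Nh}{\mathcal N_{\rm h}}
\newcommand{\fn}{\mathfrak n}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[The Lee--Huang--Yang Formula Across the Dimensional Crossover]{The Lee--Huang--Yang Formula Across the Dimensional Crossover of a Confined Bose Gas}
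\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a three-dimensional Bose gas confined in one or two directions by periodic boundary conditions, in the thermodynamic limit along the remaining directions. The interaction is repulsive, radial and of finite range, and it may have a hard core. We determine the ground state energy density to second order, with a remainder that is uniform in the confining widths. The only small parameter is the inverse number of particles in a healing volume. A single formula covers the three-dimensional, the quasi-two-dimensional and the weakly coupled quasi-one-dimensional gas, and every regime between them. In particular, we prove the 3D--2D and 3D--1D crossover laws predicted in 2018 by Ilg, Kumlin, Santos, Petrov and B\"uchler and by Zin, Pylak, Wasak, Gajda and Idziaszek.
\end{abstract}

\maketitle
\tableofcontents

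\section{Introduction}

A low-dimensional Bose gas is produced by squeezing a three-dimensional one. The confinement changes the collisions of two particles, which is the origin of confinement-induced resonances \cite{Ol,PS}. It also changes the collective zero-point motion that produces the second order term of the energy. When the width of the gas is comparable to its healing length, these two effects are of the same size, all transverse modes take part, and the gas is neither three-dimensional nor low-dimensional. This regime matters for quantum droplets, in which the first order energy nearly cancels. Its second order energy was computed, without proof, by Ilg, Kumlin, Santos, Petrov and B\"uchler \cite{Ilg} and by Zin, Pylak, Wasak, Gajda and Idziaszek \cite{Zin}, for periodic confinement in one or two directions.

The mathematical theory is well developed at the ends of the crossover. In $\mathbb R^3$ the first order is due to Dyson \cite{Dy} and Lieb and Yngvason \cite{LY}. The Lee--Huang--Yang correction \cite{LHY} was proved as a lower bound by Fournais and Solovej \cite{FS1,FS2}. The upper bound is due to Yau and Yin \cite{YY} for regular potentials (see also \cite{BCS}), and to Basti, Brooks, Cenatiempo, Olgiati and Schlein \cite{BB1,BB2} for hard cores and general potentials. The analogous formula for a strictly planar gas was proved by Fournais, Girardot, Junge, Morin and Olivieri \cite{FGJMO}. For confined three-dimensional gases, the first order energy was found by Lieb, Seiringer and Yngvason \cite{LSY} and by Schnee and Yngvason \cite{SY}.

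The starting point of the present work is the paper of Chen, Wu and Zhang \cite{CWZ}, who asked for the second order description of the passage from three to two dimensions. Building on \cite{BBCS}, they obtained the second order energy for smooth potentials on a torus of size $1\times1\times d$ with $d\to0$, in the Gross--Pitaevskii regime. There the healing length is comparable to the long sides of the box. Thus the volume is finite, and the thickness is always much smaller than the healing length. To our knowledge, no second order result was available in the thermodynamic limit for the crossover itself, either to two dimensions or to one. We prove such a result here, uniformly over the whole weakly interacting regime.

Let $v:\mathbb R^3\to[0,\infty]$ be measurable, radial and supported in $\{|x|\le R_0\}$. Its scattering length $a$, which we assume to be positive, is given by
\[
8\pi a=\inf_{\omega\in\dot H^1(\mathbb R^3)}\int 2|\nabla\omega|^2+v(1-\omega)^2 .
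\]
The particles move in
\[
\X=\mathbb R^3/\Gamma,\qquad \Gamma=d_1\mathbb Z\times d_2\mathbb Z\times d_3\mathbb Z,\qquad 4R_0\le d_3\le d_2\le d_1=\infty,
\]
where $\infty\mathbb Z=\{0\}$. Thus $\X$ is the whole space, a slab ($d_3<d_2=\infty$), or a tube ($d_2<\infty$). Let $\Lambda_L$ be the torus obtained by replacing every infinite period by $L$. With $v$ periodized, let $E(N,L)$ be the infimum of the quadratic form of
\begin{equation}\label{H}
H_N=\sum_{j=1}^N-\Delta_{x_j}+\sum_{i<j}v(x_i-x_j)
\end{equation}
over normalized symmetric functions on $\Lambda_L^N$. We write $e(\rho)$ for any limit point of $E(N,L)/|\Lambda_L|$ as $L\to\infty$ and $N/|\Lambda_L|\to\rho$. Our estimates hold for all limit points.

The coupling constant of the confined gas is the two-body scattering amplitude in $\X$ at negative energy,
\begin{equation}\label{t}
t(\kappa)=\inf_{\omega\in H^1(\X)}\int_\X 2|\nabla\omega|^2+2\kappa^2\omega^2+v(1-\omega)^2,\qquad \kappa>0 .
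\end{equation}
The healing length $\kappa^{-1}$ at density $\rho$ is defined by
\begin{equation}\label{kappa}
\kappa^2=2\rho\,t(\kappa).
\end{equation}
This equation has at most one solution, and it has one whenever $\rho a^3\le(128\pi)^{-1}$; see Section \ref{sec:main}. We put $t=t(\kappa)$ and define the healing volume and the small parameter by
\begin{equation}\label{eps}
\V=\kappa^{-1}\min(\kappa^{-1},d_2)\min(\kappa^{-1},d_3),\qquad \eps=\frac1{\rho\V}.
\end{equation}
Finally, $\int_k$ denotes integration over the momenta of $\X$. It is $\int dk_j/2\pi$ in a direction with $d_j=\infty$, and $d_j^{-1}\sum_{k_j\in2\pi\mathbb Z/d_j}$ in the other directions.

\subsection{Main Theorems}

Set
\[
\phi(s)=\sqrt{s^2+s}-s-\frac12+\frac1{8(s+1)},\qquad s\ge0 .
\]

\begin{theorem}[For all widths]\label{thm1}
For every $C_0$ there are $C,\eps_0,\eta>0$ with the following property. Let $R_0\le C_0a$ and $4R_0\le d_3\le d_2\le\infty$, and let $\rho,\kappa$ satisfy \eqref{kappa} with $\eps\le\eps_0$. Then
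\begin{equation}\label{main}
e(\rho)=\frac12t\rho^2+\frac{\kappa^2}2\int_k\phi\Big(\frac{k^2}{\kappa^2}\Big)+t\rho^2\eps\,\mathcal E,
\qquad -C\eps^\eta\le\mathcal E\le\frac C{|\ln\eps|}.
\end{equation}
\end{theorem}

The second term in \eqref{main} is negative and of exact order $t\rho^2\eps$, in every geometry. When the widths are large compared with the range of $v$, the formula can be written in closed form. Let
\[
\cR(\kappa)=-\kappa+\sum_{\gamma\in\Gamma\setminus\{0\}}\frac{e^{-\kappa|\gamma|}}{|\gamma|},\qquad
\sigma(dq)=\frac{16}\pi q^2\sqrt{1-q^2}\,dq\quad\text{on }[0,1].
\]
The measure $\sigma$ has total mass one.

\begin{theorem}[Universal form]\label{thm2}
Under the assumptions of Theorem \ref{thm1},
\begin{equation}\label{universal}
e(\rho)=\frac{4\pi a\rho^2}{1+a\int\cR(q\kappa)\,\sigma(dq)}\left\{1+\eps\,O\Big(\frac1{|\ln\eps|}+\frac{R_0^2}{d_3^2}\Big)\right\}.
\end{equation}
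\end{theorem}

\begin{corollary}[For slabs and tubes]\label{cor}
Let $R_0\le C_0a$ and $d=d_3$.
\begin{enumerate}[$(1)$]
\item Let $a/d\to0$ while $\lambda=d\sqrt{16\pi a\rho}$ stays in a compact subset of $(0,\infty)$. For the slab $d_2=\infty$ and for the square tube $d_2=d$,
\[
e(\rho)=4\pi a\rho^2\Big(1+\frac ad\,\mathcal C(\lambda)+o\Big(\frac ad\Big)\Big),
\]
where $\mathcal C$ is, respectively,
\begin{align*}
\mathcal C_{\rm slab}(\lambda)&=\frac{32\lambda}{15\pi}+2\int\ln\big(1-e^{-q\lambda}\big)\,\sigma(dq),\\
\mathcal C_{\rm tube}(\lambda)&=\frac{32\lambda}{15\pi}-\sum_{m\in\mathbb Z^2\setminus\{0\}}\frac1{|m|}\int e^{-q\lambda|m|}\,\sigma(dq).
\end{align*}
\item For slabs, $\eps\le C/|\ln(\rho a^3)|$ when $\rho a^3$ is small. Hence \eqref{main} and \eqref{universal} hold as $\rho a^3\to0$, uniformly over all thicknesses $d\in[4R_0,\infty]$.
\end{enumerate}
\end{corollary}

\begin{remark}
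\
\begin{enumerate}[$(1)$]
\item The functions in Corollary \ref{cor}(1) are the crossover laws predicted in \cite{Ilg,Zin}. The first appears in this form in \cite{Ilg}. The second is the formula given there for tubes, after Poisson summation.

\item For $\Gamma=\{0\}$, \eqref{universal} is the Lee--Huang--Yang formula
\[
e(\rho)=4\pi a\rho^2\Big(1+\frac{128}{15\sqrt\pi}\sqrt{\rho a^3}+o\big(\sqrt{\rho a^3}\big)\Big).
\]
This case is known \cite{FS2,BB2}, with a better remainder in the upper bound. As $\lambda\to\infty$, the second term of $\mathcal C_{\rm slab}$ adds $-\pi^2\kappa/(90d^4)$ to the energy density. This is the Casimir energy of phonons with sound speed $\kappa$, compare \cite{SH}.

\item For a slab with $\kappa d\to0$ and $a/d\to0$, \eqref{universal} gives
\[
d\,e(\rho)=\frac{4\pi(\rho d)^2}{-\ln(\kappa^2a_{\rm 2D}^2)+4\ln2-2\gamma_E-\frac12+o(1)},\qquad a_{\rm 2D}=2d\,e^{-\gamma_E-d/2a},
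\]
where $\gamma_E$ is Euler's constant. This is the planar formula of \cite{FGJMO}, with the effective scattering length of \cite{LBW}. Also, $\mathcal C_{\rm slab}(\lambda)=2\ln\lambda+O(1)$ for small $\lambda$. This is the infinite volume counterpart of the term of order $\ln d^{-1}$ found in \cite{CWZ}.

\item For small $\lambda$ we have $\mathcal C_{\rm tube}(\lambda)\sim-32/(3\lambda)$. This is the weak coupling correction $-\frac4{3\pi}\sqrt{\gamma_{\rm LL}}$ of Lieb and Liniger \cite{LL}, with $\gamma_{\rm LL}=4\pi a/(\rho d^4)$. In this regime $\eps$ is of order $\sqrt{\gamma_{\rm LL}}$, so the condition $\eps\to0$ excludes exactly the strongly correlated one-dimensional gas. Tubes with $d_3\ll d_2$ are allowed, so the theorems also cover the passage from two dimensions to one.

\item As in \cite{CWZ}, the confinement is periodic. We do not treat harmonic confinement, where the condensate has a nontrivial transverse profile.
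\end{enumerate}
\end{remark}

\subsection{Outline of the Proof}

We avoid treating the dimensions one after another. The two-body problem \eqref{t} is solved once, in $\X$ and at the healing scale, so it already contains the three-dimensional and the low-dimensional correlations. After that, the geometry enters only through a count of momenta and one bound on the Green function, and both are uniform in the widths.

For the lower bound we localize to Neumann cells slightly larger than the healing length, as in \cite{LY,HHNST}. We then complete two squares. The first replaces $v$ by its product $g$ with the scattering solution. This idea is from \cite{BFS,FS1}, and we apply it to all pairs of low modes, in the spirit of Brooks \cite{Br}. The second square uses the kinetic energy of a single particle in the high modes. Its diagonal part cancels the ultraviolet term exactly, and its off-diagonal part is bounded by the number of particles in the high modes. What remains is a Hamiltonian with few modes, to which Bogoliubov's argument applies directly. The same estimate on small cells gives the condensation that is needed. We pass this information to large cells with two overlapping partitions, an idea taken from Junge \cite{Ju}; see also \cite{CLN}. Localization in the number of low excitations and the softening of hard cores follow the pattern of \cite{FS2}.

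For the upper bound we use a pure Jastrow state whose correlations extend beyond the healing length. Its energy depends only on the pair correlation function of a classical gas, by the Jackson--Feenberg identity \cite{Fe}. The usual cluster expansion does not converge for this gas. However, the function $1-F$, where $F$ is the Boltzmann factor of a pair, is almost positive definite. Kondratiev, Kuna and Ohlerich \cite{KKO} observed that positive definiteness gives a Poincar\'e inequality at every activity, by the Bochner identity of \cite{BCDP}. We use this inequality to compute the pair correlation function in any volume.

Section \ref{sec:cells} fixes the notation and Section \ref{sec:scat} treats the two-body problem. In Section \ref{sec:props} we state three estimates, from which the theorems are deduced in Section \ref{sec:main}. The lower bounds are proved in Sections \ref{sec:high} and \ref{sec:bog}, and the upper bound in Section \ref{sec:jas}.

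\section{Cells and Fock Space Formalism}\label{sec:cells}

Unless $\kappa$ is displayed, we choose the unit of length so that $\kappa=1$. Then
\[
\rho t=\tfrac12,\qquad \V=\min(1,d_2)\min(1,d_3),\qquad t=\tfrac12\eps\V .
\]
Constants $C$ depend only on $C_0$, and $\eps$ is always sufficiently small. The symbol $|x|$ denotes the distance to the origin in the space under consideration. To include the tori $\Lambda_L$, we also allow a finite period $d_1\ge1$ in the auxiliary results. We have
\begin{equation}\label{count}
\int_k\mathbf 1_{|k|\le r}\le\frac{C(r+d_1^{-1})(1+r)^2}{\V},\qquad
\int_k(1+k^2)^{-b}\le\frac{C_b}\V\quad(b>\tfrac32).
\end{equation}

A \emph{cell of size $\ell$} is a product $\Omega=I_1\times I_2\times I_3$. Each $I_j$ is either the whole circle $\mathbb R/d_j\mathbb Z$, with $d_j\le\ell$, or an interval of length between $1/400$ and $\min(\ell,d_j)$. The first factor is always an interval. We let $\ell_*$ be the length of the shortest interval factor, and $\delta(y)$ the distance from $y$ to $\partial\Omega$. The periods of the circle factors generate a lattice $\Gamma'\subset\Gamma$, and $\Omega\subset\X'=\mathbb R^3/\Gamma'$. The operator $H_n^\Omega$ is \eqref{H} on $L^2_s(\Omega^n)$, with Neumann conditions on $\partial\Omega$ and with $v$ periodized by $\Gamma'$. We put
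\[
\fn=\frac{|\Omega|}\V,\qquad \tau=\frac t{|\Omega|},\qquad\text{so that}\quad C^{-1}\le\fn\le C(1+\ell)^3,\quad \tau\fn=\frac t\V .
\]

Let $u_p$ be the real orthonormal basis of products of sines and cosines with $-\Delta u_p=p^2u_p$ on $\Omega$, and with $u_0=|\Omega|^{-1/2}$. Then $|u_p|^2\le8/|\Omega|$ and $|\nabla u_p|\le C|p||\Omega|^{-1/2}$. For $r\ge1$, at most $C\fn r^3$ modes have $|p|\le r$. Given $M\ge1$, the set $\cP=\{p:|p|\le M\}$ of \emph{low modes} therefore satisfies
\begin{equation}\label{modes}
J:=|\cP|\le C\fn M^3,\qquad \sum_{p\in\cP}\frac1{p^2+1}\le C\fn M,\qquad\sum_{p\notin\cP}|p|^{-4}\le\frac{C\fn}M .
\end{equation}
Let $P$ project onto the low modes, let $P'$ project onto the nonzero low modes, and let $Q=1-P$. A subscript indicates the particle on which an operator acts. With $a_p^*,a_p$ the creation and annihilation operators of $u_p$, we write
\[
\N_0=a_0^*a_0,\qquad \Nl=\sum_iP'_i,\qquad\Nh=\sum_iQ_i,\qquad\N_+=\Nl+\Nh=n-\N_0 .
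\]

We use Neumann bracketing in the following form. Suppose that a torus or a cell is partitioned into cells $\Omega$, and that $H_n^\Omega\ge\mu n-E_\Omega+b\N_+$ for each cell and all $n\ge0$. Then the Hamiltonian of the whole region satisfies
\begin{equation}\label{bracket}
H_N\ge\mu N-\sum_\Omega E_\Omega+b\sum_{i=1}^N(1-\Pi)_i ,
\end{equation}
where $\Pi$ projects onto the functions that are constant on each cell. Indeed, split the configuration space according to the cell of each particle, and drop the interactions across the cuts.

\section{Properties of the Scattering Equation}\label{sec:scat}

The kernel of $(-\Delta+\kappa^2)^{-1}$ on $\X$ is
\[
G_\kappa(x)=\sum_{\gamma\in\Gamma}\frac{e^{-\kappa|x+\gamma|}}{4\pi|x+\gamma|}.
\]
Let $v$ be bounded, let $\omega$ be the minimizer in \eqref{t}, and put $f=1-\omega$ and $g=vf$. The Euler--Lagrange equation reads $(-\Delta+\kappa^2+v/2)f=\kappa^2$. By the maximum principle $0<\inf f\le f\le1$. Moreover,
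\begin{equation}\label{scat}
\omega=\tfrac12G_\kappa*g,\qquad \int g=t(\kappa).
\end{equation}
Likewise, the zero energy problem in $\mathbb R^3$ gives a function $g^0\ge0$ with $g^0=v(1-\frac12G^0*g^0)$ and $\int g^0=8\pi a$, where $G^0(x)=(4\pi|x|)^{-1}$.

For general $v$ let $v_m=\min(v,m)$. As $m\to\infty$, the quantities $a$, $t(\kappa)$ and $E(N,L)$ computed with $v_m$ increase to those of $v$. This follows from weak compactness of the minimizers, Rellich's theorem and Fatou's lemma.

\begin{lemma}\label{lem:t}
Let $d_1=\infty$ and $d_3\ge4R_0$.
\begin{enumerate}[$(1)$]
\item For all $\kappa>0$ we have $8\pi/t(\kappa)\ge1/a-\kappa$ and
\[
\frac{8\pi}{t(\kappa)}=\frac1a+\cR(\kappa)+O\big(\kappa^2R_0+R_0^2d_3^{-3}\big).
\]
\item If $R_0\le C_0a$ and \eqref{kappa} holds with $\kappa=1$, then $R_0\le C\eps$.
\item Let $v$ be bounded and let $t_L$ be defined by \eqref{t} on $\Lambda_L$, with $\kappa=1$. Then $0\le1/t_L-1/t\to0$ as $L\to\infty$, uniformly in $v$ for fixed $R_0$.
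\end{enumerate}
\end{lemma}

\begin{proof}
By monotone approximation we may take $v$ bounded. Suppose that $g=v(1-\frac12G*g)$ and $\bar g=v(1-\frac12\bar G*\bar g)$ for two even kernels, with integrals $t$ and $\bar t$. Then $\int g(1-\frac12\bar G*\bar g)=\int\bar g(1-\frac12G*g)$, that is,
\begin{equation}\label{compare}
\frac1t-\frac1{\bar t}=\frac12\iint\frac{\bar g(x)}{\bar t}\,(G-\bar G)(x-y)\,\frac{g(y)}t\,dx\,dy .
\end{equation}
The right side is half an average of $G-\bar G$ over $\{|x|\le2R_0\}$, with respect to an even probability measure. This gives (3), because the additional images on $\Lambda_L$ are positive and their sum tends to zero.

Now take $G=G_\kappa$ and $\bar G=G^0$. The term $\gamma=0$ of $4\pi(G-\bar G)$ is $(e^{-\kappa|x|}-1)/|x|$, which lies between $-\kappa$ and $-\kappa+\kappa^2R_0$. The other terms are positive, and their second derivatives are bounded by $C|\gamma|^{-3}$, since $|x+\gamma|\ge|\gamma|/2$. Their linear Taylor terms average to zero. As $\Gamma$ has rank at most two, $\sum_{\gamma\ne0}|\gamma|^{-3}\le Cd_3^{-3}$. This proves (1).

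Finally, uniformly in $x$,
\begin{equation}\label{images}
\sum_{\gamma\in\Gamma}e^{-|x+\gamma|/2}\le C/\V .
\end{equation}
Hence \eqref{compare} gives $1/t\le C/a+C/(d_3\V)$, and $R_0/\eps=R_0\V/(2t)\le C$.
\end{proof}

The many-body estimates will be proved under the following assumption, in which $\eps$ is simply a small parameter. Their constants do not depend on $\sup v$.

\medskip
\noindent\textbf{Assumption (S).} The potential $v\ge0$ is bounded, invariant under the coordinate reflections, and supported in $\{|x|\le R_0\}$ with $R_0\le C\eps$. All periods are at least $4R_0$, and $d_1\ge1$. The coupling $t=t(1)$ satisfies $\eps\V/4\le t\le\eps\V$.
\medskip

\begin{lemma}\label{lem:omega}
Assume \textup{(S)}.
\begin{enumerate}[$(1)$]
\item Let $\Gamma'$ be generated by some or all of the periods, let $G'$ be the kernel of $(-\Delta+1)^{-1}$ on $\mathbb R^3/\Gamma'$, and let $\omega'=\frac12G'*g$. Then
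\[
\omega'\le\omega\le1,\qquad \omega'(x)\le\frac{C\eps\,e^{-|x|/2}}{|x|+\eps}.
\]
\item $|\hat g(k)-t|\le Ct\min(1,\eps^2k^2)$, and $\int\omega^b\le C\eps^b\V$ for $b\in\{1,2,\frac52\}$.
\item The function $U=\frac12vf^2+|\nabla\omega|^2+\omega^2$ satisfies $\int U=t/2$ and $\int_{|x|>\sqrt\eps}U\le Ct\sqrt\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $G'\le G_1$. By \eqref{images}, $G'(x)\le C\V^{-1}e^{-|x|/2}/|x|$. This gives the last bound in (1) for $|x|\ge2R_0$. For smaller $|x|$ use $\omega'\le1$ and $R_0\le C\eps$.

The first bound in (2) holds because $g\ge0$ is even. Next, $\int\omega=t/2$ and $|\hat\omega|\le t/(1+k^2)$. The cases $b=2$ and $b=5/2$ follow from the Hausdorff--Young inequality and \eqref{count}.

The identity in (3) is the definition of $t$. On $\{|x|>\sqrt\eps\}$ we have $v=0$ and $\omega\le\omega_0:=C\sqrt\eps$. Testing $2(-\Delta+1)\omega=g$ with $\min(\omega,\omega_0)$ gives $\int_{\omega\le\omega_0}(|\nabla\omega|^2+\omega^2)\le t\omega_0/2$.
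\end{proof}

We shall also use two representations. With the probability measure $\nu(dq)=\frac4\pi\sqrt{1-q^2}\,dq$ on $[0,1]$, for which $\sigma=4q^2\nu$, we have
\begin{equation}\label{stieltjes}
\sqrt{1+\frac1s}-1=\frac12\int\frac{\nu(dq)}{s+q^2},\qquad
\phi(s)=\frac18\int\Big(\frac1{s+1}-\frac1{s+q^2}\Big)\sigma(dq).
\end{equation}
The first is an elementary integral. The second follows on multiplying it by $s$. In particular, $\phi<0$, $|\phi(s)|\le C(1+s)^{-2}$, and $|\nabla_k\phi(k^2)|\le C(1+k^2)^{-5/2}$.

\section{Energy Estimates}\label{sec:props}

The first proposition gives the energy of a cell up to a logarithm times the second order, and it controls the excitations.

\begin{proposition}\label{prop:bec}
Assume \textup{(S)} with $d_1=\infty$, and let $\Omega$ be a cell of size $\ell\ge1$. For all $n\ge0$ and $\mu\in[0,1]$,
\[
H_n^\Omega\ge\mu n-\frac{\mu^2}{2\tau}-C\fn|\ln\eps|+\frac{\N_+}{C\ell^2}.
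\]
\end{proposition}
\noindent\emph{Proof.} See Section \ref{sec:bec}.

\medskip
The second proposition identifies the second order term. A \emph{large cell} is a cell of size $\ell=\eps^{-\alpha}$ in which $I_j$ is the whole circle if $d_j\le\ell$, and an interval of length in $[\ell/2,\ell]$ otherwise. Here $\alpha>0$ is a small constant.

\begin{proposition}\label{prop:lower}
Assume \textup{(S)} with $d_1=\infty$, and assume $\int v\le\eps^{-3/2}t$. If $\alpha$ is small enough, then for every large cell and all $n\ge0$,
\[
H_n^\Omega\ge\frac n2-\frac{|\Omega|}{8t}+\frac{|\Omega|}2\int_k\phi(k^2)-C\fn\frac{|\ln\eps|}\ell .
\]
\end{proposition}
\noindent\emph{Proof.} See Section \ref{sec:lower}.

\medskip
The third proposition is the matching upper bound, in arbitrarily large volume.

\begin{proposition}\label{prop:upper}
Assume \textup{(S)} on a finite torus $\Lambda$ with $d_1\ge|\ln\eps|$, and put $\rho=(1+\eps^2)/(2t)$. Let $E(N)$ be the ground state energy of $N$ bosons on $\Lambda$. There is a probability distribution $(p_N)$ with mean $\rho|\Lambda|$ and variance at most $\rho|\Lambda|/\eps$ such that
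\[
\frac1{|\Lambda|}\sum_Np_NE(N)\le\frac12t\rho^2+\frac12\int_k\phi(k^2)+\frac C{\V|\ln\eps|}.
\]
Here $t$ and $\int_k$ refer to $\Lambda$.
\end{proposition}
\noindent\emph{Proof.} See Section \ref{sec:jas}.

\section{Proof of the Main Theorems}\label{sec:main}

We first discuss \eqref{kappa}. The function $t$ is an infimum of affine functions of $\kappa^2$ with positive constant terms, and the infimum is attained. Hence $\kappa^2/t(\kappa)$ is continuous and strictly increasing. By Lemma \ref{lem:t}(1), it tends to zero as $\kappa\to0$, because $\cR(\kappa)=O(1/\kappa)$. By the same lemma, $t(\kappa)\le16\pi a$ for $\kappa\le1/(2a)$. So for $\rho a^3\le(128\pi)^{-1}$ there is a solution, and it satisfies $\kappa^2\le32\pi a\rho$.

\subsection{Proof of Theorem \ref{thm1}}

Take $\kappa=1$, so that $\frac12t\rho^2=\rho/4$ and $t\rho^2\eps=1/(2\V)$. By Lemma \ref{lem:t}(2), $R_0\le C\eps$.

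\emph{Lower bound.} Choose $m$ so large that the coupling of $v_m$ is at least $(1-\eps^{3/2})t$. Let $g_m$ and $\omega_m=1-f_m$ be the corresponding solutions, and set
\[
\tilde g=(1-\eps^{3/2})g_m,\qquad \tilde f=1-(1-\eps^{3/2})\omega_m,\qquad \tilde v=\tilde g/\tilde f .
\]
Since $\tilde f\ge\max(f_m,\eps^{3/2})$, we have $\tilde v\le v$ and $\int\tilde v\le\eps^{-3/2}\tilde t$, where $\tilde t=\int\tilde g=t(1+O(\eps^{3/2}))$. Also $1-\tilde f=\frac12G_1*\tilde g$, so $\tilde f$ is the scattering solution of $\tilde v$ and $\tilde t$ is its coupling. Thus Proposition \ref{prop:lower} applies to $\tilde v$. Partition $\Lambda_L$ into large cells and use \eqref{bracket}:
\[
e(\rho)\ge\frac\rho2-\frac1{8\tilde t}+\frac12\int_k\phi(k^2)-\frac{C\eps^\alpha|\ln\eps|}\V .
\]
The first two terms equal $\rho/4+O(\eps^{1/2}/\V)$. This is the lower bound, with $\eta=\alpha/2$.

\emph{Upper bound.} Let $t_{m,L}$ be the coupling of $v_m$ on $\Lambda_L$. By Lemma \ref{lem:t}(3), $(1-\eps^2)t\le t_{m,L}\le t$ for all large $m$ and $L$. Apply Proposition \ref{prop:upper} to $v_m$ on $\Lambda_L$. The density there lies between $(1+\eps^2)\rho$ and $(1+3\eps^2)\rho$. If $N/|\Lambda_L|\to\rho$, Chebyshev's inequality gives $\sum_{N'<N}p_{N'}\to0$ as $L\to\infty$, uniformly in $m$. The ground state energy is nonnegative and nondecreasing in the particle number, because $v_m\ge0$. Hence the energy $E_m(N,L)$ of $v_m$ satisfies
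\[
\frac{E_m(N,L)}{|\Lambda_L|}\le\frac12t\rho^2(1+C\eps^2)+\frac12\int_k\phi(k^2)+\frac C{\V|\ln\eps|}+o(1),
\]
where $\int_k$ now refers to $\X$, and $o(1)\to0$ as $L\to\infty$ uniformly in $m$. Let $m\to\infty$ and then $L\to\infty$. \hfill$\Box$

\subsection{Proof of Theorem \ref{thm2}}

Take $\kappa=1$. Evaluating $G_q-G_1$ at the origin gives
\[
\int_k\Big(\frac1{k^2+q^2}-\frac1{k^2+1}\Big)=\frac{\cR(q)-\cR(1)}{4\pi}.
\]
By \eqref{stieltjes}, formula \eqref{main} therefore reads
\[
e(\rho)=\frac12t\rho^2\Big(1-y+O\Big(\frac\eps{|\ln\eps|}\Big)\Big),\qquad y=\frac t{8\pi}\int(\cR(q)-\cR(1))\,\sigma(dq)=O(\eps).
\]
Replace $1-y$ by $1/(1+y)$. By Lemma \ref{lem:t}(1),
\[
\frac{8\pi}t(1+y)=\frac1a+\int\cR(q)\,\sigma(dq)+O\big(R_0+R_0^2d_3^{-3}\big).
\]
Since $t=\eps\V/2$ and $\V\le\min(1,d_3)$, the last error has relative size $O(\eps^2+\eps R_0^2/d_3^2)$. \hfill$\Box$

\subsection{Proof of Corollary \ref{cor}}

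(1) For $\kappa'd$ in a compact subset of $(0,\infty)$, Lemma \ref{lem:t}(1) gives $t(\kappa')=8\pi a(1+O(a/d))$. Hence $\kappa d=\lambda(1+O(a/d))$, and $\eps$ is comparable to $a/d$. We have $\int q\,\sigma(dq)=32/(15\pi)$ and $\sum_{m\in\mathbb Z\setminus\{0\}}e^{-x|m|}/|m|=-2\ln(1-e^{-x})$. Thus $d\int\cR(q\kappa)\sigma(dq)=-\mathcal C(\kappa d)$ in both cases. Since $\mathcal C$ is continuous, \eqref{universal} gives the claim.

(2) For a slab, $\eps=2t\max(\kappa,1/d)$. If $\kappa d\ge1$, this is at most $C\sqrt{\rho a^3}$. If $\kappa d<1$, Lemma \ref{lem:t}(1) gives
\[
\frac{16\pi}\eps=\frac da+2\ln\frac1{\kappa d}+O(1)\ge\ln\frac1{\kappa a}-C ,
\]
and we conclude by $\kappa^2\le32\pi a\rho$. \hfill$\Box$

\section{Renormalization of the High Modes}\label{sec:high}

In this section and the next we assume (S) with $d_1=\infty$. We write $\la\,\cdot\,\ra$ for the expectation in the state $\Psi$.

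\begin{proposition}\label{prop:high}
Let $\Omega$ be a cell, let $200\le M\le\eps^{-1/4}$, $2\le n\le7/\tau$ and $0\le\theta\le J^{-2}$. Let $\Psi$ be a normalized symmetric $H^1$ function in the spectral subspace $\Nl\le\theta n$. Then
\begin{multline}\label{high}
\la H_n^\Omega\ra\ge\Big\la\sum_{p\in\cP}p^2a_p^*a_p+\frac12\sum_{p,q,r,s\in\cP}W_{pqrs}a_p^*a_q^*a_sa_r+16\Nh\Big\ra\\
-\frac{C\fn}{\ell_*}-CJ^6\theta\big(\fn+\la\Nl\ra\big).
\end{multline}
The coefficients do not depend on $\Psi$, and they satisfy
\begin{align}
W_{pqrs}&=t\int_\Omega u_pu_qu_ru_s+O\big(\tau\eps(M+|\ln\eps|)\big),\label{W1}\\
W_{0000}&\ge\tau+\frac{\tau^2}2\sum_{p\in\cP}\frac1{p^2+1}-C\tau\eps\Big(\frac{|\ln\eps|}{\ell_*}+\frac1M\Big).\label{W2}
\end{align}
\end{proposition}

\begin{proof}
In convolutions, functions on $\Omega$ are extended by zero to $\X'$. If $h$ is a product of $j\in\{1,2\}$ low modes, then
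\begin{equation}\label{approx}
|g*h-th|(y)\le Ct|\Omega|^{-j/2}\big(\eps M+\mathbf 1_{\delta(y)\le R_0}\big),\qquad y\in\Omega .
\end{equation}
The term $\eps M$ is absent if $h$ is constant. The layer $\{\delta\le R_0\}$ has volume at most $C\eps|\Omega|/\ell_*$.

\emph{Step 1: the two squares.} Let $\Phi=P_1P_2\Psi$ and $g_{ij}=g(x_i-x_j)$, and similarly for $v$, $f$ and $\omega$. We expand $v_{12}|\Psi-f_{12}\Phi|^2\ge0$, using $vf=g$, $vf^2=g-g\omega$ and the symmetry of $\Psi$. This gives
\begin{equation}\label{square1}
\la v_{12}\ra\ge\la\Phi,g_{12}(1+\omega_{12})\Phi\ra+2\re\la Q_1Q_2\Psi,g_{12}\Phi\ra+4\re\la Q_1P_2\Psi,g_{12}\Phi\ra .
\end{equation}
The potential energy is $\binom n2\la v_{12}\ra$. The second term of \eqref{square1} contributes $n\re\la Q_1\Psi,\Xi\ra$ to it, where
\[
\Xi=\sum_{j=2}^nQ_1Q_jg_{1j}P_1P_j\Psi .
\]
Let $T=-\Delta-20$ on the range of $Q$, and let $T^{-1}$ vanish on the range of $P$. Then $0\le T^{-1}\le2M^{-2}$. The kinetic energy of the high modes is $n\la Q_1\Psi,T_1Q_1\Psi\ra+20\la\Nh\ra$. Completing the square,
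\begin{multline}\label{square2}
n\la Q_1\Psi,T_1Q_1\Psi\ra+n\re\la Q_1\Psi,\Xi\ra\ge-\frac n4\la\Xi,T_1^{-1}\Xi\ra\\
\ge-\frac12\binom n2\la g_{12}\Phi,T_1^{-1}g_{12}\Phi\ra-\frac{n^3}4|Z| .
\end{multline}
In the diagonal terms of $\la\Xi,T_1^{-1}\Xi\ra$ we have used $Q_2\le1$. The off-diagonal terms are absent for $n=2$. Otherwise, after commuting $Q_2$ and $Q_3$ to the opposite sides, each of them equals
\[
Z=\la g_{12}P_1P_2Q_3\Psi,\;T_1^{-1}g_{13}P_1P_3Q_2\Psi\ra .
\]

\emph{Step 2: the off-diagonal term.} Suppressing the variables $x_4,\dots,x_n$, write
\[
P_1P_2Q_3\Psi=\sum_{p,q\in\cP}u_p(x_1)u_q(x_2)\chi_{pq}(x_3).
\]
By symmetry, $P_1P_3Q_2\Psi=\sum u_r(x_1)u_s(x_3)\chi_{rs}(x_2)$. Integrating first over $x_2$ and $x_3$, we find that $Z$ is the sum over $p,q,r,s$, and the integral over the suppressed variables, of
\[
\iint\big[u_p\,g*(u_q\chi_{rs})\big](x)\;T^{-1}(x,x')\;\big[u_r\,g*(u_s\overline{\chi_{pq}})\big](x')\,dx\,dx' .
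\]
By Young's inequality, $\|u_p\,g*(u_q\chi)\|_2\le8\tau\|\chi\|_2$. Hence $|Z|\le128\tau^2M^{-2}(\sum\|\chi_{pq}\|)^2$. Now $\|\chi_{00}\|^2\le\la\Nh\ra/n$, and
\[
\sum_{(p,q)\ne(0,0)}\|\chi_{pq}\|^2\le2\la P_1'Q_3\ra=\frac{2\la\Nl\Nh\ra}{n(n-1)}\le\frac{4\theta\la\Nh\ra}n .
\]
As $\theta J^2\le1$, we get $(\sum\|\chi_{pq}\|)^2\le10\la\Nh\ra/n$. Therefore
\begin{equation}\label{off}
\frac{n^3}4|Z|\le320(n\tau)^2M^{-2}\la\Nh\ra\le\la\Nh\ra .
\end{equation}

\emph{Step 3: the diagonal term.} Let $G^\Omega=(-\Delta+1)^{-1}$ on $\Omega$. Comparing eigenvalues,
\[
T^{-1}\le G^\Omega-\sum_k\beta_k|u_k\ra\la u_k|,\qquad
\beta_k=\begin{cases}(k^2+1)^{-1},&k\in\cP,\\-42|k|^{-4},&k\notin\cP.\end{cases}
\]
The kernel of $G^\Omega$ is $G'(x-y)+\sum_{y^*}G'(x-y^*)$, where $y^*\ne y$ runs over the mirror images of $y$ in the faces of $\Omega$. It is positive and symmetric. Thus, for fixed $x_2=y$, the Schur test gives
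\[
\frac12\la g_{12}\Phi,G_1^\Omega g_{12}\Phi\ra\le\int g(x_1-y)|\Phi|^2\Big(\omega'(x_1-y)+\sum_{y^*}\omega'(x_1-y^*)\Big).
\]
Here we used the reflection invariance of $g$. For $x_1\in\Omega$ we have $|x_1-y^*|\ge\delta(y)$ and $\sum_{y^*}e^{-|x_1-y^*|/4}\le C$. By Lemma \ref{lem:omega}(1), the last bracket is at most $\omega(x_1-y)+b(y)$, where
\begin{equation}\label{b}
b(y)=\frac{C\eps\,e^{-\delta(y)/4}}{\delta(y)+\eps},\qquad \frac1{|\Omega|}\int_\Omega b\le\frac{C\eps|\ln\eps|}{\ell_*}.
\end{equation}
The term with $\omega$ cancels the term $g\omega$ in \eqref{square1} exactly. Hence $\binom n2$ times the first term of \eqref{square1}, together with the diagonal term of \eqref{square2}, is bounded below by the quartic expression in \eqref{high}, with
\begin{multline*}
W_{pqrs}=\iint_{\Omega^2}g(x-y)(1-b(y))\,(u_pu_r)(x)\,(u_qu_s)(y)\,dx\,dy\\
+\frac12\sum_k\beta_k\int_\Omega u_qu_s\,\big(g*(u_ku_p)\big)\big(g*(u_ku_r)\big).
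\end{multline*}
By \eqref{approx} and \eqref{b}, the first line is $t\int u_pu_qu_ru_s+O(\tau\eps(M+|\ln\eps|))$. By \eqref{modes}, the second line is at most $C\tau^2\sum|\beta_k|\le C\tau\eps M$ in absolute value. This proves \eqref{W1}.

When all indices vanish, the first line is at least $\tau-C\tau\eps|\ln\eps|/\ell_*$. The second line is $\frac12|\Omega|^{-2}\sum\beta_k\|g*u_k\|^2_{L^2(\Omega)}$. Each squared norm is at most $t^2$, and for $k\in\cP$ it is at least $t^2(1-C\eps M)$, by \eqref{approx}. With \eqref{modes} and $\eps M^2\le1/M$, we obtain \eqref{W2}.

\emph{Step 4: the mixed term.} It remains to bound $2n^2|\la Q_1P_2\Psi,g_{12}\Phi\ra|$. Write
\[
\Phi=\sum_{r,s\in\cP}u_r(x_1)u_s(x_2)\psi_{rs},\qquad Q_1P_2\Psi=\sum_{q\in\cP}u_q(x_2)\eta_q ,
\]
and let $h_{qrs}=Q[u_r\,g*(u_qu_s)]$. Then
\[
|\la Q_1P_2\Psi,g_{12}\Phi\ra|\le\sum_{q,r,s}\|\eta_q\|\,\|h_{qrs}\|\,\|\psi_{rs}\| .
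\]
We have $\|\eta_0\|^2\le\la\Nh\ra/n$, and $\|\eta_q\|^2\le2\theta\la\Nh\ra/n$ for $q\ne0$. Also $\|\psi_{00}\|\le1$. If one of $r,s$ is nonzero, then $\|\psi_{rs}\|^2\le\la\Nl\ra/n\le\theta$. If both are nonzero, then $\|\psi_{rs}\|^2\le2\theta\la\Nl\ra/n$.

We always have $\|h_{qrs}\|\le C\tau$. If at most one index is nonzero, then $Q[u_ru_qu_s]=0$, and \eqref{approx} gives $\|h_{qrs}\|\le C\tau\sqrt\eps$. In the same way, $\|h_{000}\|\le C\tau\sqrt{\eps/\ell_*}$. Recall that $n\tau\le7$, so $n\eps\le C\fn$. The terms with no, exactly one, and at least two nonzero indices therefore contribute at most
\[
C\sqrt{\fn/\ell_*}\,\la\Nh\ra^{1/2},\qquad CJ\sqrt{\theta\fn}\,\la\Nh\ra^{1/2},\qquad CJ^3\sqrt{\theta\la\Nl\ra}\,\la\Nh\ra^{1/2},
\]
respectively. Their sum is at most $3\la\Nh\ra+C\fn/\ell_*+CJ^6\theta(\fn+\la\Nl\ra)$. Together with \eqref{off}, this leaves $16\la\Nh\ra$ out of the $20\la\Nh\ra$ saved in Step 1.
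\end{proof}

\section{Condensation and the Bogoliubov Bound}\label{sec:bog}

We shall use twice that
\begin{equation}\label{n0}
\N_0(\N_0-1)\ge n(n-1)-2n\N_+ .
\end{equation}

\subsection{Proof of Proposition \ref{prop:bec}}\label{sec:bec}

First let $\Omega$ be a cell of size $\ell_0=1/100$, so that $\fn\le C$. Take $M=200$. Then $\cP=\{0\}$, $\Nl=0$ and $\Nh=\N_+$, so Proposition \ref{prop:high} applies to every state, with $\theta=0$. By \eqref{W1} and \eqref{n0},
\begin{equation}\label{small}
H_n^\Omega\ge\frac\tau2n^2-C|\ln\eps|+\N_+\qquad\text{for }n\tau\le7 .
\end{equation}
The cases $n=0,1$ are trivial. If $n\tau>7$, divide the particles into groups of sizes $m$ with $3\le m\tau\le7$, and drop the interactions between groups. For each group, $\frac\tau2m^2-C|\ln\eps|\ge m$, since $m\ge3/\tau\ge C^{-1}/\eps$. Hence $H_n^\Omega\ge n+\N_+$. In both cases, for $\mu\in[0,1]$,
\begin{equation}\label{small2}
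H_n^\Omega\ge\mu n-\frac{\mu^2|\Omega|}{2t}-C|\ln\eps|+\N_+ .
\end{equation}

Now let $\Omega$ have size $\ell\ge1$. We construct two partitions into cells of size $\ell_0$. A factor of length at most $\ell_0$ is not cut. A longer factor is divided into $2m$ equal pieces of length in $[\ell_0/4,\ell_0/2]$. The first partition joins these pieces as $(1,2),(3,4),\dots$, and the second as $(1),(2,3),\dots,(2m)$. Let $\Pi^{(1)},\Pi^{(2)}$ be the projections onto the functions that are constant on the cells of these partitions, and let $\Pi$ project onto the constants. Each is a tensor product of one-dimensional projections $\Pi_j^{(1)},\Pi_j^{(2)},\Pi_j$.

On a factor that was cut, write a function as $\bar u+u'$, where $\bar u$ is constant and $u'$ has mean zero on each piece. The quadratic form of $(1-\Pi_j^{(1)})+(1-\Pi_j^{(2)})$ is $2\|u'\|^2$ plus half the nearest-neighbour Dirichlet form of $\bar u$ on a path with $2m$ vertices. The gap of this path is at least $C^{-1}m^{-2}$, so
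\[
(1-\Pi_j^{(1)})+(1-\Pi_j^{(2)})\ge C^{-1}\ell^{-2}(1-\Pi_j).
\]
This is trivially true on a factor that was not cut. Since $1-\Pi^{(i)}\ge1-\Pi_j^{(i)}$ and $1-\Pi\le\sum_j(1-\Pi_j)$, the same inequality holds for $\Pi^{(1)},\Pi^{(2)},\Pi$. Each partition has at most $C\fn$ cells. Apply \eqref{bracket} and \eqref{small2} to both partitions, and take the average. \hfill$\Box$

\subsection{Proof of Proposition \ref{prop:lower}}\label{sec:lower}

Take $M=\ell=\eps^{-\alpha}$ and $\theta=\eps^{1/8}$. We call a quantity \emph{negligible} if it is $O(\eps^{1/16}\ell^C)$, with $C$ independent of $\alpha$. At the end $\alpha$ is chosen so small that all negligible quantities are $O(1/\ell)$, and that $\theta J^2\le1$. Let $E$ be the ground state energy of $H_n^\Omega$, and let $\Psi_0$ be a normalized ground state.

\emph{Step 1: reductions.} Suppose $|n\tau-\frac12|>\eps^{1/4}$. Proposition \ref{prop:bec} with $\mu=\frac12\pm\eps^{1/4}$, the sign being that of $n\tau-\frac12$, gives
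\[
E-\frac n2+\frac1{8\tau}\ge\frac{\eps^{1/2}}{2\tau}-C\fn|\ln\eps|\ge0 ,
\]
because $1/\tau\ge\fn/\eps$. This suffices, since $\phi<0$. For all $n$ we have $\frac\tau2n^2\ge\frac n2-\frac1{8\tau}$. It is therefore enough to prove
\begin{equation}\label{goal}
E\ge\frac\tau2n^2+\frac{|\Omega|}2\int_k\phi(k^2)-C\fn\frac{|\ln\eps|}\ell
\end{equation}
when $|n\tau-\frac12|\le\eps^{1/4}$ and $E\le\frac\tau2n^2$. In this case $C^{-1}\le n\eps\le C\ell^3$. Proposition \ref{prop:bec} with $\mu=n\tau$ gives
\begin{equation}\label{apriori}
\la\Psi_0,\N_+\Psi_0\ra\le C\ell^2\fn|\ln\eps|\le\ell^6 .
\end{equation}

\emph{Step 2: localization in $\Nl$.} Let $\vartheta$ be equal to $1$ on $[0,\theta n/2]$, equal to $0$ on $[\theta n,\infty)$, and affine in between. Write $\vartheta$ also for $\vartheta(\Nl)$. By \eqref{apriori}, $\|\vartheta\Psi_0\|^2\ge1/2$. Since $\Psi_0$ is an eigenvector,
\[
\la\vartheta\Psi_0,(H_n^\Omega-E)\vartheta\Psi_0\ra=-\tfrac12\la\Psi_0,[\vartheta,[\vartheta,H_n^\Omega]]\Psi_0\ra .
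\]
The kinetic energy commutes with $\vartheta$. Let $S_0,S_1,S_2$ be the spectral projections of $P_1'+P_2'$. The operator $\Nl-P_1'-P_2'$ commutes with these and with $v_{12}$. Therefore
\[
|\la\Psi_0,[\vartheta,[\vartheta,v_{12}]]\Psi_0\ra|\le\frac C{(\theta n)^2}\sum_{j=0}^2\|v_{12}^{1/2}S_j\Psi_0\|^2 .
\]
A function in the span of the low modes has $\|u\|_\infty^2\le8J|\Omega|^{-1}\|u\|_2^2$. Using this in the variable that carries $P'$, we get for $j=1,2$
\[
\|v_{12}^{1/2}S_j\Psi_0\|^2\le\frac{CJ\int v}{|\Omega|}\|P_1'\Psi_0\|^2\le\frac{CJ\eps^{-3/2}\tau\ell^6}n .
\]
For $j=0$ we use $S_0=1-S_1-S_2$ and $\binom n2\|v_{12}^{1/2}\Psi_0\|^2\le E\le n$. After summing over pairs, the double commutator is bounded by $C(\theta n)^{-2}(n+\eps^{-3/2}\ell^C)$, which is negligible.

Thus $\Psi=\vartheta\Psi_0/\|\vartheta\Psi_0\|$ has energy $E$ up to a negligible error. It lies in the subspace $\Nl\le\theta n$, and $\la\N_+\ra\le2\ell^6$. We apply Proposition \ref{prop:high} to it. The first error in \eqref{high} is $O(\fn/\ell)$, and the second is negligible.

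\emph{Step 3: the low modes.} We sort the quartic terms in \eqref{high} by the number of nonzero indices, and use \eqref{W1} and $n\tau=\frac12+O(\eps^{1/4})$.

With three or four nonzero indices, we have $|W_{pqrs}|\le C\tau$ and $|\la a_p^*a_q^*a_sa_r\ra|\le n\sqrt\theta\la\Nl\ra$. These terms are negligible.

With one nonzero index, the integral in \eqref{W1} vanishes, and the expectation is at most $n^{3/2}\la\Nl\ra^{1/2}$. These terms are $O(\eps^{1/2}\ell^C)$, hence negligible.

With two nonzero indices, the expectations are at most $Cn(\la\Nl\ra+1)$, so the error in \eqref{W1} is again negligible. The main part is
\[
2\tau\N_0\Nl+\frac{n\tau}2\sum_{p\in\cP\setminus\{0\}}(b_p^*b_p^*+b_pb_p),\qquad b_p=\frac{a_0^*a_p}{\sqrt n}.
\]
Here $2\tau\N_0\Nl=2\tau(n-\N_+)\Nl$ may be replaced by $\Nl$, and $n\tau$ by $\frac12$, with negligible errors.

With no nonzero index, \eqref{n0}, \eqref{W1} and \eqref{W2} give the lower bound
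\[
\frac\tau2n^2-\frac14+\frac1{16}\sum_{p\in\cP}\frac1{p^2+1}-\frac12\la\N_+\ra-C\fn\frac{|\ln\eps|}\ell .
\]
The term $-\frac12\Nh$ is absorbed by $16\Nh$. Altogether,
\begin{multline*}
E\ge\frac\tau2n^2-\frac14+\frac1{16}\sum_{p\in\cP}\frac1{p^2+1}-C\fn\frac{|\ln\eps|}\ell\\
+\sum_{p\in\cP\setminus\{0\}}\Big\la\big(p^2+\tfrac12\big)a_p^*a_p+\tfrac14(b_p^*b_p^*+b_pb_p)\Big\ra .
\end{multline*}
On the $n$-particle space, $b_p^*b_p\le a_p^*a_p$ and $[b_p,b_p^*]\le1$. Choose $x\ge y>0$ with $x^2+y^2=p^2+\frac12$ and $xy=\frac14$. Expanding $(xb_p^*+yb_p)(xb_p+yb_p^*)\ge0$ shows that each summand in the last line is at least
\[
-y^2=\tfrac12\big(\sqrt{p^4+p^2}-p^2-\tfrac12\big).
\]
The constant $-\frac14$ is the value of this expression at $p=0$. Hence
\[
E\ge\frac\tau2n^2+\frac12\sum_{p\in\cP}\phi(p^2)-C\fn\frac{|\ln\eps|}\ell .
\]

\emph{Step 4: from the sum to the integral.} Since $\phi<0$, we may extend the sum to all modes. We compare $|\Omega|^{-1}\sum_p$ with $\int_k$, one direction at a time. In a circle direction the two measures agree. In an interval direction, both are Riemann sums for $\int dk_j/2\pi$ with mesh at most $C/\ell$, or the integral itself. On an even function $h$ they differ by at most $C\ell^{-1}\int|h'|$. Now $|\nabla_k\phi(k^2)|\le C\prod_j(1+k_j^2)^{-5/6}$, and in direction $j$ both measures integrate $(1+k_j^2)^{-5/6}$ to at most $C/\min(1,d_j)$. The total difference is therefore at most $C/(\ell\V)$. This proves \eqref{goal}. \hfill$\Box$

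\section{The Jastrow State}\label{sec:jas}

In this section we prove Proposition \ref{prop:upper}. We work on the finite torus $\Lambda$ and write $s=k^2$. Note that $\rho\V$ is comparable to $1/\eps$. Let $K=\beta|\ln\eps|$, with a small constant $\beta\in(0,1)$. The notation $A\lesssim B$ means $|A|\le e^{CK}B$, with $C$ independent of $\beta$, and $\tilde O(B)$ denotes a quantity $\lesssim B$. Only finitely many such factors occur. We choose $\beta$ so that all of them are at most $\eps^{-1/8}$.

\subsection{The Pair Factor}

With $q_K=\max(q,1/K)$, define
\[
A(k)=\frac12\int\frac{\nu(dq)}{s+q_K^2},\qquad B(k)=\frac1{2(s+1)},\qquad w=\frac1{2\rho}\int(G_{q_K}-G_1)\,\nu(dq).
\]
Then $w\ge0$ and $\rho\hat w=A-B$. Moreover $0\le A\le CK(1+s)^{-1}$ and $0\le A-B\le A/(1+s)$. Also $\rho\Delta w=\frac12\int(q_K^2G_{q_K}-G_1)\nu(dq)$. From these facts, \eqref{count} and the Hausdorff--Young inequality,
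\begin{equation}\label{w}
\rho\int w\le CK,\qquad w\lesssim\eps,\qquad \rho\int|\Delta w|^b\lesssim\eps^{b-1}\quad(b=1,2,\tfrac52).
\end{equation}
Lemma \ref{lem:omega}(2) gives $\rho\int\omega^b\le C\eps^{b-1}$ for the same $b$. Since $\hat\omega=\hat gB$, it also gives
\begin{equation}\label{omegahat}
|2\rho\hat\omega-B|\le C\min\big\{\eps^{1/2}(1+s)^{-3/4},\,(1+s)^{-1}\big\}.
\end{equation}

The trial states are
\[
\Psi_N=\prod_{i<j}F(x_i-x_j)^{1/2},\qquad F=f^2e^{-w}.
\]
Put $h=1-F\in[0,1)$. We have $h\le2\omega+w$ and $|h-2\omega-w|\le C(\omega^2+w^2)$. Using $\omega^4\le\omega^{5/2}$, \eqref{w} and \eqref{omegahat}, we obtain
\begin{equation}\label{h}
\begin{gathered}
\rho\int h\le CK,\qquad\rho\int h^2\lesssim\eps,\\
\sup_k|\rho\hat h-A|\lesssim\eps^{1/2},\qquad\int_k|\rho\hat h-A|^2\lesssim\frac{\eps^{1/2}}\V .
\end{gathered}
\end{equation}

\subsection{The Classical Gas}

Let $X$ be the random finite subset of $\Lambda$ whose law on $N$-point configurations is proportional to $z^N\Psi_N^2\,dx_1\cdots dx_N/N!$. Put $p_N=\mathbb P(|X|=N)$ and
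\[
r(x)=r(x,X)=z\prod_{y\in X}F(x-y)\le z .
\]
Directly from the definition we have the Georgii--Nguyen--Zessin identity
\begin{equation}\label{gnz}
\E\sum_{x\in X}u(x,X\setminus x)=\E\int r(x,X)\,u(x,X)\,dx .
\end{equation}
In particular, the density is $\E r(x)$, and the two-point density is $F(x-y)\,\E[r(x)r(y)]$.

\begin{lemma}\label{lem:z}
There is $z\lesssim\rho$ for which the density equals $\rho$.
\end{lemma}

\begin{proof}
The density is continuous in $z$ and is at most $z$. Suppose that it is at most $\rho$, and fix $x$. The probability that $h(x-y)>\frac12$ for some $y\in X$ is at most $4\rho\int h^2\le\frac14$. The probability that $\sum_{y\in X}h(x-y)>4\rho\int h$ is at most $\frac14$. Outside these two events, $r(x)\ge z\exp(-8\rho\int h)$, because $1-h\ge e^{-2h}$ for $h\le\frac12$. Thus $z\le2\rho\exp(8\rho\int h)$. For larger $z$ the density exceeds $\rho$, and the claim follows from \eqref{h}.
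\end{proof}

We fix this $z$. Since $A\ge0$, \eqref{h} gives $z\hat h\ge-\frac12$. Define $D_x\Theta(X)=\Theta(X\cup x)-\Theta(X)$. The next lemma is a finite volume version of the criterion in \cite{KKO}, and we include its proof.

\begin{lemma}\label{lem:poincare}
If $\Theta$ grows at most linearly in $|X|$, then $\Var\Theta\le2z\int\E|D_x\Theta|^2dx$.
\end{lemma}

\begin{proof}
We may take $\Theta$ real. For $u=u(x,X)$ put $D^*u=\sum_{x\in X}u(x,X\setminus x)-\int r(x)u(x)\,dx$. By \eqref{gnz},
\begin{equation}\label{adjoint}
\E[\Theta\,D^*u]=\E\int r(x)\,u(x)\,D_x\Theta\,dx .
\end{equation}
Let $\mathcal L=D^*D$. Then $\mathcal L=|X|+\int r-\mathcal B-\mathcal B^*$, where $\mathcal B\Theta=\int r(x)\Theta(X\cup x)\,dx$. By \eqref{gnz}, $\|\mathcal B\Theta\|^2\le z|\Lambda|\,\E[|X|\Theta^2]$. The operator $\mathcal B$ shifts the particle number by one, so $\mathcal B^*$ obeys the same bound with $|X|+1$. By the Kato--Rellich theorem, $\mathcal L\ge0$ is self-adjoint on the domain of $|X|$. The bounded functions that vanish for large $|X|$ form a core. Since $r>0$, the kernel consists of the constants.

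As $r(x,X\cup y)=r(x)F(x-y)$, we have
\begin{multline*}
D_yD^*u=u(y)+\sum_{x\in X}(D_yu)(x,X\setminus x)\\
-\int r(x)F(x-y)D_yu(x)\,dx+\int r(x)h(x-y)u(x)\,dx .
\end{multline*}
Take $u(x)=D_x\Theta$ with $\Theta$ in the core. Insert this formula into \eqref{adjoint} with $D^*u$ in place of $\Theta$, and apply \eqref{gnz} to the sum. The result is the Bochner identity
\begin{multline*}
\E(\mathcal L\Theta)^2=\E\int ru^2+\E\iint r(x)r(y)F(x-y)(D_xD_y\Theta)^2\\
+\E\iint(ru)(x)\,h(x-y)\,(ru)(y).
\end{multline*}
The second term is nonnegative. The third is at least $-\frac1{2z}\E\int r^2u^2\ge-\frac12\E\int ru^2$. Thus $\mathcal L^2\ge\frac12\mathcal L$, and the spectral gap is at least $\frac12$. Since $r\le z$ and $|X|$ has finite moments, the lemma follows.
\end{proof}

In particular $\Var|X|\le2z|\Lambda|\le\rho|\Lambda|/\eps$, as required in Proposition \ref{prop:upper}.

\begin{lemma}\label{lem:pair}
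Uniformly in $x$ and in the volume,
\[
\rho^{-2}\E[r(x)r(0)]=1+\frac1\rho\int_k\frac{A^2}{1+A}e^{ik\cdot x}+\tilde O(\eps^{5/4}).
\]
\end{lemma}

\begin{proof}
Let $\zeta(x)=\sum_{y\in X}h(x-y)-\rho\int h$, which has mean zero. We have $D_y\zeta(x)=h(x-y)$ and $D_yr(x)=-h(x-y)r(x)$. By Lemma \ref{lem:poincare} and \eqref{h}, both $\zeta(x)$ and $r(x)/\rho$ have variance $\lesssim\eps$. Furthermore,
\[
D_y\big(r(x)/\rho+\zeta(x)\big)=h(x-y)\big(1-r(x)/\rho\big).
\]
A second application of the lemma gives $\E|r(x)/\rho-1+\zeta(x)|^2\lesssim\eps^2$. Hence
\begin{equation}\label{linear}
\rho^{-2}\E[r(x)r(0)]-1=\E[\zeta(x)\zeta(0)]+\tilde O(\eps^{3/2}).
\end{equation}
Put $n_k=\sum_{y\in X}e^{-ik\cdot y}$ and $S(k)=\Var(n_k)/(\rho|\Lambda|)$. By translation invariance,
\begin{equation}\label{zeta}
\E[\zeta(x)\zeta(0)]=\frac1\rho\int_k(\rho\hat h)^2S(k)e^{ik\cdot x}.
\end{equation}

To compute $S$, let $Z_k=\int r(x)e^{-ik\cdot x}dx+\rho\hat h(k)n_k$. Then
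\[
D_yZ_k=\int(\rho-r(x))\,h(x-y)\,e^{-ik\cdot x}dx .
\]
By Lemma \ref{lem:poincare}, $\Var Z_k\le2z|\Lambda|(\int h)^2\Var r(0)\lesssim\eps\rho|\Lambda|$, and also $\Var n_k\lesssim\rho|\Lambda|$. For $u(x)=e^{-ik\cdot x}$ we have $D^*u=(1+\rho\hat h(k))n_k-Z_k$. Apply \eqref{adjoint} with $\Theta=\overline{n_k-\E n_k}$. This gives
\[
(1+\rho\hat h(k))\Var n_k=\rho|\Lambda|+\E[\Theta Z_k]=\rho|\Lambda|\big(1+\tilde O(\eps^{1/2})\big).
\]
By \eqref{h}, $S=(1+A)^{-1}+\tilde O(\eps^{1/2})$ uniformly in $k$. Also $\int_kA^2\lesssim1/\V$. So \eqref{h} and the Cauchy--Schwarz inequality give $\int_k|(\rho\hat h)^2-A^2|\lesssim\eps^{1/4}/\V$. Insert these estimates into \eqref{zeta} and \eqref{linear}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:upper}}

The function $\ln\Psi_N$ is bounded and belongs to $H^2$. Integration by parts gives $\int|\nabla\Psi_N|^2=-\frac12\int\Psi_N^2\Delta\ln\Psi_N$. Hence the mean energy $\mathcal H$ of the normalized trial states, with weights $p_N$, satisfies
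\[
\frac{2\mathcal H}{|\Lambda|}=\int\E[r(x)r(0)]\;F\big(v-\tfrac12\Delta\ln F\big)\,dx .
\]
From $\Delta\omega=\omega-\frac12vf$ we compute $F(v-\frac12\Delta\ln F)=e^{-w}I$, where
\[
I=U+\omega+\tfrac12\Delta w-2\omega^2-\omega\Delta w+\tfrac12\omega^2\Delta w .
\]
By Lemma \ref{lem:omega} and \eqref{w}, $\rho\int|I|\lesssim1$. Lemma \ref{lem:pair} gives
\[
e^{-w(x)}\rho^{-2}\E[r(x)r(0)]=1+\chi(x)+\tilde O(\eps^{5/4}),\qquad \rho\hat\chi=\frac{A^2}{1+A}-(A-B)=B-\frac A{1+A}.
\]
The first expression for $\hat\chi$ shows that $\rho\hat\chi\lesssim(1+s)^{-2}$. So \eqref{count} yields $\chi\lesssim\eps$ and $\chi(x)-\chi(0)\lesssim\eps|x|^{1/2}$. With Lemma \ref{lem:omega}(3),
\[
\int U\chi=\frac t2\chi(0)+\tilde O(t\eps^{5/4}).
\]
Next, $\rho\int(\omega^2+\omega|\Delta w|)\lesssim\eps$. By H\"older's inequality, $\rho\int\omega^2|\Delta w|\le\rho\int\omega^{3/2}|\Delta w|\lesssim\eps^{3/2}$. Finally, $\int U=\int\omega=t/2$ and $\int\Delta w=0$. Consequently
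\begin{multline*}
\frac{2\mathcal H}{|\Lambda|}=t\rho^2+\rho^2\Big\{\frac t2\chi(0)+\int\chi\big(\omega+\tfrac12\Delta w\big)-2\int\omega^2-\int\omega\Delta w\Big\}
+\tilde O\Big(\frac{\eps^{1/4}}\V\Big).
\end{multline*}
We evaluate the bracket by Plancherel's identity. By \eqref{omegahat} and \eqref{count} with $b=7/4$, we may replace $\rho\hat\omega$ by $B/2$, and $\rho t$ by $\frac12$, at the cost of $\tilde O(\eps^{1/2}/\V)$. Then $\rho^2$ times the bracket becomes
\begin{multline*}
\int_k\Big\{\Big(B-\frac A{1+A}\Big)\Big(\frac14+\frac B2-\frac s2(A-B)\Big)-\frac{B^2}2+\frac{sB}2(A-B)\Big\}\\
=\int_k\Big\{\frac B4+\frac{sA^2-A}{2(1+A)}\Big\},
\end{multline*}
where we used $(1+s)B=\frac12$. The last integrand equals
\[
\phi(s)+\frac{\big(\sqrt{s+1}-\sqrt s\,(1+A)\big)^2}{2(1+A)} .
\]
By \eqref{stieltjes}, for $s>0$,
\[
\sqrt{s+1}-\sqrt s\,(1+A)=\frac{\sqrt s}2\int_0^{1/K}\Big(\frac1{s+q^2}-\frac1{s+K^{-2}}\Big)\nu(dq).
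\]
This quantity is nonnegative, at most $1$, and at most $C(K|k|)^{-3}$. At $s=0$ the left side equals $1$. Since $d_1\ge K$, \eqref{count} gives $\int_k\min(1,(K|k|)^{-6})\le C/(K\V)$. We conclude that
\[
\frac{\mathcal H}{|\Lambda|}\le\frac12t\rho^2+\frac12\int_k\phi(k^2)+\frac C\V\Big(\frac1K+\eps^{1/8}\Big).
\]
As $\sum_Np_NE(N)\le\mathcal H$ and $K=\beta|\ln\eps|$, the proposition follows. \hfill$\Box$

\end{document}
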